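\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Mod}{\mathbf{Mod}\,}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\title{Reconstruction of Vertex Operator Algebras and Their Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

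\begin{abstract}
Write $\Mod\cV$ for the category of \textit{all} ordinary modules of a vertex operator algebra (VOA) $\cV$. We prove that every unitary braided fusion category, and in particular every unitary modular tensor category, is ribbon equivalent to $\Mod\cV$ for a simple self-contragredient VOA $\cV$ of CFT-type. This is the reconstruction conjecture with strong rationality weakened to complete reducibility of ordinary modules; we do not obtain $C_2$-cofiniteness. It follows that every braided $G$-crossed extension of a pointed modular category, whatever its module-map, is the category of all $G$-twisted modules of a VOA. We first solve the genus-zero crossing equations, using a vanishing theorem on the moduli space of pointed rational curves. We then impose commutator relations which destroy every unwanted module and intertwining operator.
\end{abstract}

\section{Introduction}

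Vertex operator algebras (VOAs) produce braided tensor categories, and much of the theory of their extensions and orbifolds can be read off from those categories. This paper concerns the opposite direction.

The modules of a \textit{strongly rational} VOA form a modular tensor category (MTC) \cite{Hu2}. The \textit{reconstruction conjecture} predicts that every unitary MTC arises in this way (see e.g.\ \cite{EG}). Its orbifold version asks whether every braided $G$-crossed extension of such a category consists of the twisted modules of some VOA.

So far the conjecture has been attacked one family at a time. Pointed categories come from lattices. Evans--Gannon \cite{EG} realized the twisted doubles of finite groups. Gannon--Riesen \cite{GR}, whose paper is our starting point, realized all group-theoretical MTCs. They also realized the $G$-crossed extensions of pointed MTCs in which $G$ fixes all simples, and some in which it acts fixed-point freely. For nonsolvable groups these results assumed the strong rationality of orbifolds, since proved by Riesen \cite{Rie}. The Haagerup centre was recently realized by Riesen, T.-C.~Huang and Jiao (see \cite{TH,DJX}), and further families are treated in \cite{ER,CGY,LL}. Without unitarity the conjecture is false \cite{LL}. All of these constructions begin with known VOAs, and none applies to a category given abstractly.

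Our main result, Theorem \ref{main}, begins with the category alone. For any unitary braided fusion category $\bC$, we construct a simple self-contragredient VOA $\cV$ of CFT-type with
$$\Mod\cV\cong\bC$$
as ribbon categories. Here $\Mod\cV$ is the whole category of ordinary modules, as in \cite{GR}. So every module is completely reducible, and $\cV$ has no simple modules or intertwining operators besides those prescribed by $\bC$. In particular $\cV$ is rational in the sense of Huang--Lepowsky \cite{HL}. The orbifold version follows for every finite $G$ and every action on the simples (Corollary \ref{orb}). So does an action of any unitary fusion category, such as the extended Haagerup, on a VOA with $\Mod\cV\cong\mathbf{Vec}$ (Corollary \ref{fus}).

This falls short of the original conjecture. We do not prove that $\cV$ is $C_2$-cofinite or unitary, and we say nothing about modules with infinite-dimensional weight spaces. Indeed our central charge is any real $c>1$, and for irrational $c$ the VOA cannot be strongly rational. The strongly rational form of the conjecture remains open.

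We build $\cV$ from its correlation functions, in the spirit of Gaberdiel--Goddard \cite{GG} and Huang \cite{Hu1}. Each correlator is a section of a bundle on $\Mbar_{0,n}$ whose polar parts are dictated by shorter correlators. Unitarity of $\bC$ makes $L^2$ methods available for this interpolation problem. The rank condition which keeps weight spaces finite-dimensional resembles the flat extensions of moment matrices in \cite{CF}. Our positivity proofs use weighted graphs and cyclic orders, as in Fedorchuk \cite{Fed}.

Solving the crossing equations gives a VOA with \textit{some} modules governed by $\bC$. The main difficulty is to remove all others. Suppose $\cV$ contains fields $a_1,\ldots,a_D$ and $b_1,\ldots,b_D$ such that $a_i(y)b_j(0)$ has a pole of bounded order, with leading coefficient $\delta_{ij}\zeta$. If $D$ is large compared with the low levels of a module, some combination of the $a_i$ vanishes on those levels, and hence so does $\zeta$. We impose infinitely many such relations, with $D\to\infty$.

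Section 3 solves the crossing equations in the presence of these relations. Section 4 shows which vectors $\zeta$ can be treated in this way, and Section 5 shows that these suffice. Section 6 completes the proof. The positivity estimate is in the Appendix. Everything is governed by a height function $\mu$, shown in Figure 1.

$$\begin{tikzpicture}[scale=.9]
\draw[->] (0,0)--(11,0) node[right]{$\log s$};
\draw[->] (0,0)--(0,3.2) node[above]{$\mu(s)$};
\draw[thick] (0,.7)--(1,.7)--(3.3,3)--(4.3,2)--(6,2)--(7,1)--(8.8,1)--(10.6,2.8);
\node[above] at (5.2,2) {\small plateau}; \node[below] at (5.1,2) {\small $h_0+2K$};
\node[above] at (7.9,1) {\small valley}; \node[below] at (7.9,1) {\small $h_0+K$};
\end{tikzpicture}$$
\textbf{Figure 1: One stage of the construction.} Products of length $s$ contribute no new fields of weight below $\mu(s)$. The vectors $\zeta$ have lengths on the plateau, and the fields $a_i,b_j$ have lengths in the valley. Successive valleys rise to infinity.

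\section{Background}

\subsection{Realization by VOAs}

Fix a unitary braided fusion category $\bC$ with its canonical twist $\theta$, and a real number $c>1$. The letters $X,Y,Z$ run over representatives of the simple objects. Modules are ordinary: $L_0$ is diagonalizable with finite-dimensional eigenspaces, and its spectrum is bounded below in each coset of $\Z$. We write $Y(v,y)=\sum v_{(j)}y^{-j-1}$, and $\overline M$ for the product of the weight spaces of $M$.

\begin{theorem}\label{main}
There is a simple self-contragredient VOA $\cV$ of CFT-type and central charge $c$, with modules $M(X)$ and $M(1)=\cV$, such that:

\smallskip\noindent$\mathbf{(a)}$ the $M(X)$ are simple and inequivalent, and every $\cV$-module is a finite direct sum of them;

\smallskip\noindent$\mathbf{(b)}$ there are linear isomorphisms $\alpha\mapsto\mathcal Y_\alpha$ from $\Hom_\bC(Y\otimes Z,X)$ onto the spaces of all intertwining operators of type $\binom{M(X)}{M(Y)\,M(Z)}$;

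\smallskip\noindent$\mathbf{(c)}$ products and iterates of the $\mathcal Y_\alpha$ converge, their associativity and skew-symmetry are given by the associator and braiding of $\bC$, and $e^{2\pi iL_0}=\theta_X$ on $M(X)$.

\smallskip\noindent Thus $\Mod\cV$ carries the tensor structure of \cite{HL,HLZ}, and is ribbon equivalent to $\bC$.
\end{theorem}

The last sentence follows from the rest. By (a) and (b), $M(Y\otimes Z)$ is a tensor product of $M(Y)$ and $M(Z)$. The identities in (c) are those which define the associativity and braiding isomorphisms.

\subsection{Fields and correlators}

A \textit{generator} $\gamma$ is a symbol with a type $X_\gamma$, a weight $h_\gamma>1$ satisfying $e^{2\pi ih_\gamma}=\theta_{X_\gamma}$, and a \textit{length} $\lambda_\gamma\in\Z_{>0}$. Weights are rational, since twists are roots of unity. There will be finitely many generators of each length. A \textit{cluster} $S$ is a finite set whose points are labelled by generators; $h_S$ and $\lambda(S)$ are its total weight and length.

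The spaces $\Hom(\bigotimes_{i\in S}X_i,X)$ form a unitary local system on the configuration space of $S$ in $\C$. Let $\cO(S;X)_k$ consist of the holomorphic sections $f$ of its dual which are homogeneous of degree $k-h_S$, and for which $\|f\|\prod_{i<j}|z_i-z_j|^{h_i+h_j}$ is locally bounded. By Deligne's regularity theorem \cite{Del}, finitely many homogeneous sections of moderate growth span the fibres of the local system. Multiply them by a power of the discriminant and pair with $f$. This embeds $\cO(S;X)=\bigoplus_k\cO(S;X)_k$ in a graded free module of finite rank:
\begin{equation}\label{emb}\cO(S;X)\hookrightarrow\C[z_i:i\in S]^{\oplus r}.\end{equation}
In particular its graded pieces are finite-dimensional, and vanish for $k\ll0$.

For $A\subseteq S$, put $z_A=x+qu$ and decompose according to the object into which $A$ fuses. Then $q^{h_A}f$ has a convergent expansion in rational powers of $q$. The least exponent is the \textit{order of $f$ along $A$}. If $S=S_1\sqcup\cdots\sqcup S_r$ and we expand in all the $S_i$ at once, the coefficient of $\prod q_i^{k_i}$ lies in a sum of spaces $\bigotimes\cO(S_i;Y_i)_{k_i}$. On the graded duals $W^0(S;X)$ this defines products
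$$[w_1(x_1)\cdots w_r(x_r)]_\alpha\in\overline{W^0(S;X)},\qquad w_i\in W^0(S_i;Y_i),\quad\alpha\in\Hom(\textstyle\bigotimes Y_i,X).$$
They are holomorphic and symmetric. By uniqueness of Laurent expansions they are also \textit{associative}: if some of the points are closer to $x$ than all the others, we may replace them by the homogeneous components of their product, inserted at $x$, and sum. We often suppress $\alpha$, positions and types.

The Lie algebra $\mathfrak d$ spanned by the $L_n$, $n\ge-1$, acts on $W^0(S;X)$ by the transposes of $\sum_i(z_i^{n+1}\partial_i+(n+1)h_iz_i^n)$. Induce to the Virasoro algebra at central charge $c$:
$$\widetilde W(S;X)=U(\mathfrak n)\otimes W^0(S;X),\qquad\mathfrak n=\mathrm{span}\{L_{-n}:n\ge2\}.$$
The products extend uniquely by the conformal Ward identities \cite{BPZ}. These use the vector field $(y-x_i)^{1-n}\partial_y$ to trade $L_{-n}$ at $x_i$ for elements of $\mathfrak d$ at the other points, together with modes acting on the product. Symmetry and associativity persist, by uniqueness. The empty cluster gives the Virasoro VOA, with vacuum $\mathbf 1$.

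Let $W(X)$ be the sum of all $\widetilde W(S;X)$, identified along isomorphisms of clusters, modulo the ideal generated by the vectors of negative weight. Write $W(S)$ for the part coming from $S$, and $W^{\le s}$ for the part of length $\le s$. Each $W^{\le s}_k$ is finite-dimensional.

Since $c>1$, the Virasoro VOA and all Verma modules of positive weight are simple \cite{KR}. So, by block decomposition, in any Virasoro submodule of $W$ each weight space of weight $k>1$ is the direct sum of its primary vectors and the descendants of vectors of lower weight.

A \textit{system of length $N\le\infty$} is a functional $\phi$ on $W^{\le N}(1)$, with $\phi(\mathbf 1)=1$, which kills the images of the $L_n$, $n\le1$. Write $\langle\cdots\rangle=\phi[\cdots]$. Equivalently, a system is a family of M\"obius covariant \textit{correlators} $F_T\in\cO(T;1)_0$ for $\lambda(T)\le N$, natural in $T$, of order $\ge0$ along every subcluster, with $F_\emptyset=1$. Sending one point to infinity gives the invariant pairing
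$$(w',w)=\big\langle(e^{L_1}e^{\pi iL_0}w')(1)\ (e^{-L_1}w)(0)\big\rangle$$
between $W(X^*)$ and $W(X)$, defined when the total length is at most $N$. It respects weights, is symmetric up to nonzero scalars, and makes $L_n$ adjoint to $L_{-n}$.

A vector of length $\le s$ is \textit{$s$-null} if it is orthogonal to $W^{\le N-s}$. By associativity and analytic continuation, all its correlators with vectors of total length $\le N-s$ then vanish. We say simply \textit{null} when $s$ is clear. For $N=\infty$ the null vectors form an ideal, and we write $M(X)$ for the quotient of $W(X)$ by it.

\begin{lemma}\label{voa}
Suppose $N=\infty$. Assume that each $M(X)$ is nonzero with finite-dimensional weight spaces, and that $\mathbf 1$ spans the vectors of weight $<2$. Then $\cV=M(1)$ is a simple self-contragredient VOA of CFT-type, and the $M(X)$ are inequivalent simple modules. The formula $\mathcal Y_\alpha(w,x)w'=[w(x)w'(0)]_\alpha$ defines an injection from morphisms to intertwining operators, and Theorem \ref{main}(c) holds.
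\end{lemma}

\begin{proof}
For $v\in M(1)$ the components of $[v(y)w(x)w'(0)]$ are single-valued in $y$. By associativity they are rational, with the three usual expansions. This is the Jacobi identity. Part (c) restates associativity and symmetry, and the pairing identifies $M(X^*)$ with the contragredient of $M(X)$.

Take nonzero $w\in M(X)$ and $w'\in M(X^*)$, and vectors $u',u$ having nonzero two-point functions with them. Consider $\langle w'\,u\,u'\,w\rangle_\alpha$, where $\alpha$ fuses $u,u'$ to $1$. By rigidity, the component of $\alpha$ fusing $u',w$ to $1$ is nonzero. So the channel $u'w$ has a nonzero term of weight $0$. On the other hand, the expansion in the channel $uu'$ consists of matrix coefficients of $\cV$ between $w$ and $w'$. Hence $w'$ is not orthogonal to $\cV w$, and $M(X)$ is simple. If instead $w\in M(Z)$ with $Z\ne X$, the same $u,u'$ give no term of weight $0$. Hence $M(Z)\not\cong M(X)$.

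Finally, if $\mathcal Y_\alpha=0$ then the four-point functions built from $\alpha$ and its conjugate vanish. Their weight $0$ term in the crossed channel is a nonzero multiple of $\mathrm{Tr}(\alpha\alpha^*)$ times two-point functions. So $\alpha=0$.
\end{proof}

In this situation let $v\in\cV$, and let $g$ be a rational function with poles only at $0,1,\infty$. Then $v[g]=\mathrm{Res}_y\,g(y)Y(v,y)$, with $g$ expanded at infinity, acts on $\overline{M(X)}$. For any intertwining operator $\mathcal Y$ into $M(X)$, it acts on $\mathcal Y(e_1,1)e_2$ as the sum of the residues at $1$ and $0$, applied to $e_1$ and $e_2$. The jets of $g$ at $1$ and $0$ can be chosen independently. So these operators determine the actions of $\cV$ on $e_1$ and on $e_2$ separately.

Hence the span $\cF(X)\subset\overline{M(X)}$ of the products $[w(1)w'(0)]$ is a $\cV\otimes\cV$-module. It is a quotient of the semisimple module
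\begin{equation}\label{ss}\bigoplus_{Y,Z}\Hom(Y\otimes Z,X)\otimes M(Y)\otimes M(Z).\end{equation}
Say $\xi\in\overline{M(X)}$ has \textit{level $\le n$} if $v[g]\xi=0$ whenever $v$ is homogeneous and $g$ is a polynomial divisible by $(y(y-1))^{\mathrm{wt}\,v+n}$. This holds for $\mathcal Y(e_1,1)e_2$ when the $e_i$ lie at most $n$ above the lowest weights of their modules.

Conversely, split the quotient map from \eqref{ss}. An element of $\cF(X)$ of level $\le n$ then lifts to a tensor whose factors are killed by all modes lowering the weight by more than $n$. By simplicity, those factors lie at most $n$ above the lowest weights.

\subsection{A vanishing theorem}

Let $|T|\ge4$. A \textit{cut} is an unordered splitting of $T$ into two nonempty \textit{sides}; we name it by either side. If both sides have at least two points, the cut gives a boundary divisor $\Delta_S$ of $\Mbar_{0,T}$. Let $\psi_i$ be the cotangent classes and $\Delta=\sum\Delta_S$. Recall that the $\psi_i$ are nef, $\kappa=\sum\psi_i-\Delta$ is ample, and the canonical class is $\kappa-\Delta$ \cite{ACG}.

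The ribbon structure makes $\Hom(\bigotimes X_i,1)$ a local system on the moduli space of pointed spheres with nonzero tangent vectors \cite{BK}. So M\"obius covariant functions for $T$ are the sections of a vector bundle $\cE$ on the interior of $\Mbar_{0,T}$. Any local trivialization of the cotangent lines makes $\cE$ flat and unitary. The order of a section along $\Delta_S$ is its order along either side. Given rational numbers $m(S)$, let $\cE(m)$ be the locally free sheaf of sections with order $\ge m(S)$ along each $\Delta_S$. Put
$$\mathcal L(m)=\sum h_i\psi_i-\sum m(S)\Delta_S .$$

\begin{proposition}\label{van}
If $\mathcal L(m)-2\kappa$ is nef, then $H^1(\Mbar_{0,T},\cE(m))=0$.
\end{proposition}

\begin{proof}
For small $\delta>0$ the class $\mathcal L(m)-\kappa+\delta\Delta$ contains a K\"ahler form $\omega$. Write sections of $\cE$ as top forms with values in $\cE\otimes\Omega^{-1}$, where $\Omega$ is the canonical bundle. Smooth metrics on $\Omega$ and the cotangent lines give this bundle a metric with scalar curvature form. Multiply it by $\prod|s_S|^{-2(m(S)+1-\delta)}$, where $s_S$ cuts out $\Delta_S$. After multiplying by a suitable smooth positive function, the curvature on the interior is $\omega\otimes\mathrm{Id}$.

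Near a boundary point $\cE$ is an orthogonal sum of flat line bundles. So for small $\delta$, the locally square-integrable holomorphic sections are exactly those of $\cE(m)$. The interior is affine, hence complete K\"ahler. On such a manifold, a $\bar\partial$-closed $L^2$ form of type $(\mathrm{top},1)$, with values in a bundle of curvature $\omega\otimes\mathrm{Id}$, is $\bar\partial$ of an $L^2$ form \cite[Theorem VIII.6.1]{Dem}. Split a \v Cech cocycle by a partition of unity and apply this.
\end{proof}

\section{Solving the crossing equations}

\subsection{Warm-up: four points}

For four points, Proposition \ref{van} says that we may prescribe the three channels below weights $m_1,m_2,m_3$ whenever $\sum h_i\ge m_1+m_2+m_3+2$. The same count applies when the four points are themselves clusters. So the weight below which a cluster is prescribed can grow with its length, but only slowly. Also, if $a$ nearly commutes with $b$, then products of $a$'s nearly commute with products of $b$'s. So clusters containing both must be prescribed about twice as deeply as the others. The definitions below are designed around these two constraints.

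\subsection{Closing relations}

Let $h_0$ be a large absolute integer constant, fixed in the Appendix. The \textit{height} will be a function $\mu:[1,\infty)\to\Z_{\ge h_0}$ with $\mu(1)=h_0$, tending to infinity. It is constant on each $[2^j,2^{j+1})$ and jumps by at most $1$. An \textit{ascent} is an integer $\ell$ with $\mu(\ell+1)>\mu(\ell)$. For $k<\mu(s)$, let $\ell(k,s)$ be the largest integer $\ell<s$ with $\mu(\ell)\le k$, or $0$ if there is none. If nonzero, it is an ascent of height $\lfloor k\rfloor$.

All generators will satisfy $h_\gamma\ge\mu(\lambda_\gamma)$. We begin with two generators of each type, of length $1$ and weight in $[h_0,h_0+1)$. Give them zero one-point functions and nondegenerate two-point functions. This is a system of length $2$. We require of all our systems:

\smallskip\noindent\textbf{(C)} If $k<\mu(s)$ and $2s\le N$, then each $w\in W_k^{\le s}$ differs from a vector of length $\le\ell(k,s)$ by an $s$-null vector.

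\smallskip
For $N=\infty$ this implies the hypotheses of Lemma \ref{voa}, because $\ell(k,s)$ is eventually constant in $s$. Moreover each $M(X)$ has lowest weight $<h_0+1$.

A \textit{rule of depth $d$} on a cluster $S$ is a linear map $r$, from the vectors of $W(S)$ of weight $<d$, to shorter vectors of the same weight. It is \textit{obeyed} if each $w-r(w)$ is $\lambda(S)$-null.

\subsection{Commutator relations}

Let $t_r$ be the least $t$ such that $\mu\ge h_0+r$ on $[t,\infty)$. The commutator relations come in successive \textit{batches}.

\begin{definition}\label{batch}
A batch has parameters $K,\Lambda,D,\lambda\in\Z_{>0}$ and $\epsilon>0$, with $K$ larger than in the previous batch. After the previous valley (or from the start), $\mu$ increases weakly and then decreases weakly, as in Figure 1. On the rising part we require $\Lambda\ge2Kt_K$ and $\mu(\Lambda/2)\ge h_0+2K+4$. The falling part contains a \textit{plateau} where $\mu=h_0+2K$. It ends with the \textit{valley} $[\lambda,\lambda^+]$, $\lambda^+=4\Lambda\lambda/\epsilon$, where $\mu=h_0+K$.

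The batch consists of finitely many \textit{commutators} $\tau$. Each has the following data.
\begin{itemize}
\item A generator $\chi$ of some type $X$ and weight $H\ge h_0+2K+4$, such that $[\lambda_\chi/2,\,4\Lambda\lambda_\chi/\epsilon]$ lies in the plateau. At most two commutators share a given $\chi$. Put $\eta=\lfloor(H-h_0-2K)/2\rfloor$. We require $\epsilon\le\eta^{-2}$.
\item A primary vector $\zeta\in W(X)_H$, equal to $\chi$ plus shorter terms.
\item Its own generators $a_1,\ldots,a_D$, of type $1$ and weight $h_a=h_0+K+\eta$, and $b_1,\ldots,b_D$, of type $X$ and weight $H+h_0-h_a\ge h_a$. All have length $\lambda$.
\end{itemize}
No other generators have lengths on the falling part.
\end{definition}

Fix $\tau$. Its labels are of three \textit{kinds}: $a$, $b$ and $\chi$. The \textit{size} $|S|_\tau$ of a cluster counts $\epsilon$ for each point carrying a label of $\tau$, and the length for each other point. Call $S$ \textit{small} if $|S|_\tau<t_K$, and \textit{mixed} if it contains at least two kinds. A \textit{pair} is a cluster $\{a_i,b_j\}$. A \textit{star} consists of $n\ge1$ leaves, all of kind $a$ or all of kind $b$, and one centre of another kind. Put
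$$\beta(\sigma)=\#\{1\le r\le K:\ t_r>\sigma\}.$$
Substituting $\zeta$ for every $\chi$ defines a Virasoro-linear map $w\mapsto w[\zeta]$ on $W(S)$, compatible with products. The vector $w-w[\zeta]$ is shorter than $S$.

The \textit{commutator rules} are as follows. On a pair the depth is $d=H+1$. The rule sends $(a_i)_{(h_0-1)}b_j$ to $\delta_{ij}\zeta$, and sends all vectors of lower weight, and their descendants, to $0$. On any other small mixed cluster the rule is $r(w)=w-w[\zeta]$, with depth
\begin{equation}\label{depth}
d(S)=h_0+K+\beta(|S|_\tau)+\begin{cases}\lfloor\eta(1-1/\eta)^n\rfloor&\text{if $S$ is a star with $n$ leaves,}\\0&\text{otherwise.}\end{cases}
\end{equation}
We also require:

\smallskip\noindent\textbf{(Z)} $\phi(w[\zeta])=0$ for $w\in W(T)$ in two cases: when $T$ contains an $a$ or $b$ and $|T|_\tau\le\Lambda$, and when $T$ contains $\chi$ but no $a$ or $b$ and $|T|_\tau\le2\Lambda$.

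\subsection{Dual generators}

Let $\ell$ be an ascent, and suppose the system has reached length $2\ell$. Let $\bullet$ be a new symbol of length $\ell$, of any type, with weight in $[\mu(\ell),\mu(\ell)+1)$. An \textit{admissible family} is a choice of correlators $F_{T\sqcup\bullet}$, $\lambda(T)\le\ell$, obeying all rules on subclusters of $T$. The rules meant are the commutator rules and the closing rules defined below. The latter involve only earlier ascents.

For each type, the admissible families form a finite-dimensional vector space. Adjoin one \textit{dual generator} for each element of a basis, and let the two-point functions among the dual generators be zero. This preserves (C), (Z) and the commutator rules.

Call a system \textit{valid} if it satisfies (C) and (Z), obeys the commutator rules, and contains the dual generators for every ascent $\ell\le N/2$.

\begin{lemma}\label{proj}
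In a valid system let $k<\mu(s)$ and $\ell=\ell(k,s)$. Suppose $\ell\le s_0\le s$ and $s_0+\ell\le N$. Then any vector of $W_k^{\le s_0}$ orthogonal to $W^{\le\ell}$ is $s_0$-null. Moreover, each $w\in W_k^{\le s_0}$ has a projection $\bar w\in W_k^{\le\ell}$ with $w-\bar w\perp W^{\le\ell}$.
\end{lemma}

\begin{proof}
Use induction on $\ell$, and first take $s_0=\ell$. For $\ell=0$ the pairing is nondegenerate. Otherwise write the given vector as $w=u+\gamma$, where $\gamma$ is a combination of the dual generators at $\ell$ and $u$ involves only earlier generators. Then $u$ is orthogonal to those dual generators.

The correlators of any primary $w'\in W_k^{\le N-\ell}$ with the earlier generators form an admissible family. So $(w',u)=0$. Taking $w'$ of length $\le\ell$ gives $(w',\gamma)=0$. Since $\gamma$ is also orthogonal to descendants, its admissible family vanishes, and $\gamma=0$. Thus $w$ is orthogonal to all primaries of length $\le N-\ell$. It is orthogonal to descendants because the $L_nw$, $n>0$, are $\ell$-null by induction.

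For general $s_0$, the functional $(w,\cdot)$ therefore kills the radical of $W_k^{\le\ell}$. This gives $\bar w$. Now let $w\perp W^{\le\ell}$, and let $w'$ have length $s'$ with $\ell<s'\le N-s_0$. If $s'\le s_0$, apply (C) to $w'$. If $s'>s_0$, apply (C) to $w$ and then the first case. Either way $(w',w)=0$.
\end{proof}

We call $w\mapsto\bar w$ the \textit{closing rule} on $S$. Its depth is $\mu(\lambda(S))$. By the lemma it is obeyed as soon as it is defined, and it commutes with the Virasoro algebra up to null vectors.

\begin{lemma}\label{agree}
Let $A$ contain a label of $\tau$. Suppose $|A|_\tau\le\Lambda/2$, or else that $A$ contains no $a$ or $b$ and $|A|_\tau\le\Lambda$. Whenever the closing rule is defined on $u\in W(A)$, the vector $u[\zeta]$ is null, and the rule agrees with $u\mapsto u-u[\zeta]$ up to null vectors.
\end{lemma}

\begin{proof}
The length of $A$ lies on the plateau or in the valley, so $\ell<\Lambda/2$. By (Z), $u[\zeta]\perp W^{\le\ell}$. Apply Lemma \ref{proj} to $u[\zeta]$, and to the shorter vector $\bar u-u+u[\zeta]$.
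\end{proof}

\subsection{The inductive step}

For a cut $T=S\sqcup S'$, let $m(S)$ be the largest of $\mu(\min(\lambda(S),\lambda(S')))$ and the depths of any commutator rules on $S$ or $S'$. Call $T$ \textit{regular} if $h_i\ge m(\{i\})$ for all $i\in T$, and if the following hold for every $\tau$ whose $a$'s or $b$'s occur in $T$:

\smallskip\noindent\textbf{(R1)} $|T|_\tau>\Lambda$;

\smallskip\noindent\textbf{(R2)} if $\lambda(T)\le\lambda^+$, then $T$ has equally many $a$'s and $b$'s.

\begin{proposition}\label{nef}
If $T$ is regular and $|T|\ge4$, then $\mathcal L(m)-2\kappa$ is nef.
\end{proposition}

This is proved in the Appendix.

\begin{proposition}\label{step}
Given a valid system of length $N-1$ and a regular cluster $T$ of length $N$, there is a correlator $F_T$ obeying the commutator rules and the closing rule on the shorter side of every cut. If $|T|\le3$, any M\"obius covariant symmetric $F_T$ will do.
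\end{proposition}

\begin{proof}
A cut with a side $\{i\}$ imposes no condition, because $W(\{i\})$ has no weights below $m(\{i\})$. So assume $|T|\ge4$. A rule $r$ on $S$ prescribes the low-order terms of $F_T$ along $S$, by $\langle w\cdots\rangle=\langle r(w)\cdots\rangle$.

\smallskip\noindent\textit{The prescriptions are compatible.} Two rules on the same side agree, by Lemma \ref{agree}. For rules on disjoint sides, with remaining points $B$, the shorter correlators give
\begin{equation}\label{disj}\langle r(u)\,u'\,B\rangle=\langle r(u)\,r'(u')\,B\rangle=\langle u\,r'(u')\,B\rangle.\end{equation}
For a rule $r$ on $A$ and a rule $r'$ on $S=A\sqcup B$, we need
\begin{equation}\label{nest}r'[uB]-[r(u)B]\ \perp\ W(T\setminus S)\end{equation}
in the weights where $r'$ is defined. If $r'$ is a closing rule, this vector is shorter than $S$ and orthogonal to the relevant $W^{\le\ell}$. So Lemma \ref{proj} applies.

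Let $r'$ be a commutator rule of $\tau$. If $A$ contains a label of $\tau$ and is not a pair, we may take $r(u)=u-u[\zeta]$ by Lemma \ref{agree}. Otherwise $u[\zeta]=u$. In these two cases respectively,
\begin{equation}\label{subst}
[uB]-[uB][\zeta]-[r(u)B]=\big[(u-r(u))\,(B-B[\zeta])\big]-\begin{cases}0,\\ \big[r(u)\,B[\zeta]\big].\end{cases}
\end{equation}
The first term on the right contributes nothing, because $B-B[\zeta]$ is shorter than $B$. The second is a sum of vectors $w[\zeta]$ for shorter clusters $S_1$ of smaller size. These are obtained by shortening $A$, or by replacing the pair $A$ by $\chi$. If $S_1$ contains an $a$ or $b$, then $d(S_1)\ge d(S)$, and $w[\zeta]$ is null by the rule on $S_1$. If it does not, then $d(S)\le h_0+2K$, and $w[\zeta]$ is null by Lemma \ref{agree}. This proves \eqref{nest}.

\smallskip\noindent\textit{No other overlaps need be considered.} Two boundary divisors which meet correspond to $T=A\sqcup B\sqcup A'$, with cuts $A|BA'$ and $AB|A'$. We claim that $A$ or $A'$ carries a rule of the full depth $m$ of its cut. Rules of full depth can then be chosen on disjoint or nested sides.

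We may assume that $AB$ is longer than $A'$, and that $A'$ has no such rule. Then $AB$ is small and mixed for some $\tau$, and $m(AB)=d(AB)>\mu(\lambda(A'))$. Also $N\le\lambda^+$.

Suppose $BA'$ contains an $a$ or $b$ of this batch. Then either $A$ is the shorter side, or both sides of $A|BA'$ have lengths in the valley. So the closing rule on $A$ serves, unless $BA'$ is small and mixed. In that case it belongs to another commutator, by (R1). By (R2), $A$ and $A'$ are mixed, and $AB$, $BA'$ are not stars. Hence $d(A)\ge d(AB)\ge d(A')\ge d(BA')$, as required.

Suppose $BA'$ contains no $a$ or $b$ of this batch. By (R2), $A$ is mixed and $AB$ is not a star. So $\mu(\lambda(A'))<d(AB)\le h_0+2K$. Since $\lambda(A')>\Lambda/2$ by (R1), $\lambda(A')$ lies beyond the plateau, and so exceeds $\lambda(B)$. Hence $\mu(\lambda(BA'))\le\mu(\lambda(A'))+1\le d(AB)\le d(A)$. This proves the claim.

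\smallskip\noindent\textit{Local solutions.} Whether a local section obeys a rule on $S$ can be tested on a slice for the M\"obius group, with the centre $x$ of the expansion placed at a point of $S$. Indeed the rule commutes with $L_{\pm1}$ up to null vectors. So the lowest nonzero coefficient of the discrepancy, of weight $k$ say, is translation invariant in $z_S$. It is also M\"obius covariant in the other variables, with weight $k$ at $x$. It therefore cannot vanish on the slice. For the same reason it has a nonzero term of weight $k$ along the opposite side. So by \eqref{disj} with $B=\emptyset$, rules on opposite sides of a cut impose the same condition in the weights common to both.

At a point lying on just one boundary divisor, the truncated series $P$ prescribed on a slice is therefore a local solution. At a point lying on just two, use disjoint or nested sides and a common slice. By \eqref{disj} or \eqref{nest}, the two truncated series $P,P'$ have the same double truncation $P''$. Then $P+P'-P''$ is a local solution.

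\smallskip\noindent\textit{Patching.} Local solutions differ by sections of $\cE(m)$. They define a class in $H^1$ of the complement of a subvariety of codimension $3$. Removing such a subvariety does not change $H^0$ or $H^1$ of a locally free sheaf \cite{Sch}. So the class vanishes, by Propositions \ref{van} and \ref{nef}. Average the resulting global solution over the automorphisms of $T$.
\end{proof}

Once such an $F_T$ is chosen for every $T$ of length $N$, condition (C) holds at length $N$.

In particular, suppose a valid system has passed the valley of its last batch, and all its generators have length $\le N/2$. Then all clusters of length $N+1$ are regular. So we can \textit{continue} the system indefinitely, adjoining dual generators at each ascent. Along the way we may adjoin any generator $\gamma$ with $h_\gamma\ge\mu(\lambda_\gamma)$, by declaring its correlators of length $<2\lambda_\gamma$ to be zero.

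\section{Writing vectors as commutators}

\begin{proposition}\label{install}
Suppose a valid system has been continued along the rising part of $\mu$, with $K$ and $\Lambda$ as in Definition \ref{batch}. Let finitely many primary vectors $u$ be given, of weights $\ge h_0+2K+4$ and orthogonal to $W^{\le2\Lambda}$. Then for any $D$, the system extends to a valid system through the valley of a new batch, in which each $u$ is a linear combination of the vectors $\zeta$.
\end{proposition}

\begin{proof}
Choose $\epsilon$ small enough, and let $\mu$ fall through a sufficiently long plateau to a valley. For each $u$ take generators $\chi',\chi$ with the type and weight of $u$, and with lengths $l,l+1$ on the plateau. Here $l$ is much larger than $\Lambda$ and the lengths of the vectors $u$. To each $u$ we attach three commutators, with
$$\zeta_1=\chi,\qquad\zeta_2=\chi',\qquad\zeta_3=\chi+\chi'-u.$$
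Then $u=\zeta_1+\zeta_2-\zeta_3$.

\smallskip\noindent\textit{The plateau.} Let the correlators of length $<2l$ involving these generators vanish. Longer clusters are regular, so Proposition \ref{step} applies to them. We must use its freedom to arrange (Z).

For $\zeta_1$, put $F_T=0$ when $T=\chi^nS$ has size $\le2\Lambda$ and $n\ge1$. Rules inside $S$ are obeyed, by induction. If $\chi$ occurs on both sides of a cut, one side has size $\le\Lambda$. Its closing rule gives null vectors, by Lemma \ref{agree}. So this choice is allowed. Treat $\zeta_2$ in the same way.

For $\zeta_3$ we need
$$G_{n,S}=\phi\big([\chi^nS][\zeta_3]-[\chi^nS]\big)$$
to vanish whenever $\chi^nS$ has size $\le2\Lambda$. For $n=1$ this holds because $u\perp W^{\le2\Lambda}$. For $n\ge2$, $G_{n,S}$ is a sum of $n$ permuted copies of $F_T$, where $T=\chi^{n-1}\chi'S$, and of shorter correlators. Choose any solution $F_T$.

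We claim that $G_{n,S}$ is then a section of $\cE(m)$. Along a subcluster of $S$, its prescribed terms reduce to functions $G_{n,S_1}$ with $S_1$ shorter, which vanish by induction. Along any other cut, each summand factors through the closing rules in weights $<h_0+2K$. The sum is $(\overline{w'[\zeta_3]},\overline{w[\zeta_3]})-(\overline{w'},\overline w)$, where $w$ belongs to a side of size $\le\Lambda$. Both terms vanish, by Lemma \ref{agree}. So we may replace $F_T$ by $F_T-G_{n,S}/n$, which makes $G_{n,S}$ zero.

\smallskip\noindent\textit{The valley.} Adjoin the generators $a_i,b_j$. Up to length $\lambda^+$, put $F_T=0$ when (R2) fails. This obeys all rules, since they preserve the number of $a$'s minus the number of $b$'s for each commutator.

If (R1) fails for $\tau$, define $F_T$ by $\phi(w)=\phi(w-w[\zeta])$, as (Z) demands. This is consistent with the previous choice. To see that the rules are obeyed, apply \eqref{subst} with $S=T$. Its right side is killed by $\phi$, by the rules and (Z) for shorter clusters. For (C) it suffices to treat one side of each cut. Take the side with no $a$ or $b$ if there is one, and otherwise a side of size $\le\Lambda/2$. That side either has no label of $\tau$ or is covered by Lemma \ref{agree}, so \eqref{subst} applies to it.

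Finally suppose (R1) and (R2) hold. If $T=\{a_i,b_j,\gamma\}$, the rule on the pair determines the three-point function. It is zero unless $h_\gamma=H$, and is then fixed by $\delta_{ij}(\gamma,\zeta)$. Any other $T$ is regular. Indeed, suppose $T\setminus\{i\}$ is small and mixed. By (R1) and (R2) it is not a star, the point $i$ is not an $a$ or $b$, and $\lambda_i>\Lambda/2$. Hence $h_i\ge h_0+2K\ge d(T\setminus\{i\})$. So Proposition \ref{step} applies.
\end{proof}

\section{Vectors of bounded length}

Proposition \ref{install} handles vectors orthogonal to all short vectors. We now show that these account for everything we wish to remove.

Let $O_n\subset W$ be the span of the vectors $v[g]^\dagger w$, where $v\in W(1)$ is homogeneous and $g$ is a polynomial divisible by $(y(y-1))^{\mathrm{wt}\,v+n}$. Here $\dagger$ is the adjoint given by the contragredient formula \cite{FHL}, so $O_n$ does not depend on the correlators. A vector $\xi\in\overline M$ has level $\le n$ exactly when it is orthogonal to $O_n$. Let $J_n\subset W$ consist of the vectors orthogonal to all products $[w(1)w'(0)]$ with $w,w'$ of weight $<h_0+n+1$.

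\begin{proposition}\label{short}
Consider a valid system of infinite length with finitely many batches, after which $\mu$ is nondecreasing. Fix $s$. Suppose there is a generator $v$ of type $1$ and weight $h=\mu(\lambda_v)$, where $\lambda_v>s$ lies beyond the last valley. Suppose that $h$ is at least every earlier value of $\mu$ and every commutator depth. Then $J_n\subseteq O_n+(W^{\le s})^\perp$ for all $n$.
\end{proposition}

\begin{proof}
A functional vanishing on the right side is given by some $\xi\in\overline{W^{\le s}}$ of level $\le n$. It suffices to show that $\xi\in\cF$, modulo null vectors. For then $\xi$ kills $J_n$, by the last paragraph of Section 2.2.

We use only the following property: for some $p$, the vector $v[g]\xi$ is null for all $g\in I_p=(y(y-1))^p\,\C[y]$. Elements of $\cF$ have this property too. So it suffices to remove the component $\xi_S$ belonging to one cluster $S$ of maximal length, modulo shorter vectors and products $[w(1)w'(0)]$ built from $S$.

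Let $\cO^+(S)\subseteq\cO(S)$ consist of the functions whose order along each $A\subseteq S$ is at least the depth of every rule on $A$. This is a $\C[z]$-submodule stable under $\mathfrak d$. Its annihilator consists of vectors which the rules make shorter. Let $R$ be the graded dual of $U(\mathfrak n)$. Then $\xi_S$, lifted symmetrically to $\widetilde W(S)$, is a functional on $R\otimes\cO^+(S)$. We must make this functional vanish.

\smallskip\noindent\textit{There are no hidden relations on $S'=S\sqcup\{v\}$.} Take a symmetric translation invariant $f\in\cO^+(S')_k$. Then $k\ge\mu(\lambda(S'))$. So the last ascent $\ell$ of height $\lfloor k\rfloor$ satisfies $\ell\ge\lambda(S')$. Regard $f$ as a correlator $F_{S'\sqcup\bullet}$, with $\bullet$ of weight $k$ and length $\ell$ placed at infinity. Put $F_{T\sqcup\bullet}=0$ for all other $T$ of length $\le\lambda(S')$. This obeys the rules.

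All clusters $T\sqcup\bullet$ with $\lambda(T)\le\ell$ are regular. So Proposition \ref{step} extends these correlators to an admissible family, which is realized by a combination of dual generators.

The Virasoro module induced from the dual of $\cO^+(S')$ has positive weights, so it is a sum of simple Verma modules. Hence the descendants of the functions $f$ span the symmetric part of $R\otimes\cO^+(S')$. Since $v[g]\xi$ is null, $v[g]\xi_S$ vanishes on that space.

\smallskip\noindent\textit{The resulting equations.} The ring $R$ is the coordinate ring of the group of series $\varphi(y)=y+\varphi_2y^{-1}+\varphi_3y^{-2}+\cdots$. Since $v$ is primary, moving $v[g]$ past this group replaces $g$ by
$$g^\varphi=g(\varphi(y))\,\varphi'(y)^{1-h}\in R((y^{-1})).$$
Let $f\in\cO^+(S)$, and let $y$ be the position of $v$. The functions $fy^j$ and $f\sum_i(y-z_i)^{-1}$ lie in $\cO^+(S')$, because rules on clusters containing $v$ have depth at most $h+1$. Pairing with them shows that $\xi_S$ is annihilated by:
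\begin{itemize}
\item the ideal $\mathfrak a\subset R$ generated by the coefficients of negative powers of $y$ in the $g^\varphi$, $g\in I_p$;
\item the elements $\sum_ig^\varphi_+(z_i)$, $g\in I_p$, where $+$ denotes the polynomial part.
\end{itemize}

Over $R/\mathfrak a$ the series $P_j=\varphi^j(\varphi(\varphi-1))^p\varphi'^{\,1-h}$ are monic polynomials, and $\varphi=P_1/P_0$. So $R/\mathfrak a$ is finitely generated. At any of its complex points, $\varphi$ is rational and all $\varphi^jP_0$ are polynomials, which forces $\varphi=y$. Hence $\mathfrak a$ contains a power of the augmentation ideal $\mathfrak m$.

Suppose then that $\xi_S$ vanishes on $\mathfrak m^{e+1}$. Identify $\mathfrak m/\mathfrak m^2$ with $\C[y]$, taking $y^j$ dual to $L_{-j-2}$. The restriction of $\xi_S$ to $\mathfrak m^e$ is a functional on $\mathrm{Sym}^e\C[y]\otimes\cO^+(S)$, which we call its symbol.

The linear parts of the generators of $\mathfrak a$ are $hy^jg'+(h-1)jy^{j-1}g$. Subtracting the one for $(j,g)=(1,g)$ from the one for $(0,yg)$ gives $g$. So the symbol factors through
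$$\mathrm{Sym}^e(\C[y]/I_p)\otimes\cO^+(S)/\mathfrak b\,\cO^+(S),$$
where $\mathfrak b\subset\C[z]$ is generated by the $\sum_ig(z_i)$, $g\in I_p$. The zero set of $\mathfrak b$ is $\{0,1\}^S$.

Apply the Artin--Rees lemma to the embedding \eqref{emb}. It shows that $f\in\cO^+(S)$ lies in $\mathfrak b\,\cO^+(S)$ once its expansions at the points of $\{0,1\}^S$ vanish to sufficiently high order. So every functional on the second factor is a finite sum of products $[w(1)w'(0)]$. Functionals on $\C[y]/I_p$ are combinations of derivatives at $1$ and $0$. These are the symbols obtained by applying modes $L_{-j-2}$ to $w$ and $w'$.

Thus $\xi_S$ has the same symbol as a finite sum of products. Subtract that sum, increase $p$, and repeat with $e-1$ in place of $e$.
\end{proof}

\section{VOA reconstruction}

\subsection{Proof of Theorem \ref{main}}

\textit{The construction.} We build a valid system in stages $s=1,2,\ldots$, each contributing one batch with $K=s+1$ and $D=s$.

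At stage $s$, first continue the system provisionally to infinite length, letting $\mu$ rise at every power of $2$. Choose $\Lambda$ as in Definition \ref{batch}. Along the way adjoin a generator $v$ as in Proposition \ref{short}, with $\lambda_v>2\Lambda$.

For each $n\le s$ and each type, choose a basis of the vectors in $J_n$ whose length and weights are at most $s$. By Proposition \ref{short}, each basis vector is congruent modulo $O_n$ to an element of the Virasoro module $(W^{\le2\Lambda})^\perp$. That element is a sum of descendants of two sorts of vectors in this module: primaries $u$ of weight $\ge h_0+2K+4$, and vectors of smaller weight.

Choose a power of two $N_0>\lambda_v$, larger than the lengths of all vectors just used. Keep $\mu$ on $[1,N_0]$, the generators of length $\le N_0$, and their correlators of length $\le2N_0$. Discard the rest, and apply Proposition \ref{install} to the primaries $u$. The vectors of smaller weight are null in every valid extension, by Lemma \ref{proj}.

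The union of the stages is a valid system of infinite length, and $\mu\to\infty$. Let $\cV$ and $M(X)$ be given by Lemma \ref{voa}.

In both the final system and the provisional one at stage $s$, the weights $<h_0+K$ are spanned modulo null vectors by vectors of length $<t_K$. So for $n\le s$, the two systems have the same elements of $J_n$ of length $\le s$. We conclude:

\smallskip\noindent$(*)$ If $w\in J_n$ and $s$ is large, then $w$ is congruent, modulo $O_n$ and null vectors, to a sum of Virasoro descendants of vectors $\zeta$ from batch $s$.

\smallskip\noindent\textit{Arbitrary intertwining operators.} Let $E_1,E_2$ be any modules, each with weights in one coset of $\Z$. Let $\mathcal Y$ be any intertwining operator of type $\binom{M(X)}{E_1\,E_2}$. We claim that
\begin{equation}\label{inF}\mathcal Y(e_1,1)e_2\in\cF(X)\qquad\text{for all }e_i\in E_i.\end{equation}
Let $E_i^{(n)}$ be the sum of the weight spaces at most $n$ above the lowest. Let $\Xi$ be the span of the vectors in \eqref{inF} with $e_i\in E_i^{(n)}$. Then $\Xi\perp O_n$.

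Take a commutator from a batch with $D>\sum_i(\dim E_i^{(n+h_0)})^2$. There is a nonzero combination $a$ of $a_1,\ldots,a_D$ all of whose modes have zero matrix coefficients on both spaces $E_i^{(n+h_0)}$. By the rule on pairs, a suitable combination $b$ of the $b_j$ satisfies
$$a_{(h_0-1)}b=\zeta,\qquad a_{(j)}b=0\quad(j\ge h_0).$$
Put $g=y^{h_a-1}(y-1)^{h_a-h_0}$. Since $a_{(j)}$ is adjoint to $\pm a_{(2h_a-2-j)}$, we have $(\zeta,\xi)=\pm(b,a[g]\xi)$. For $\xi\in\Xi$, the operator $a[g]$ acts on $e_1$ and $e_2$ by modes raising the weight by less than $h_0$. These vanish, so $\zeta\perp\Xi$.

The vector field $(y^{j+1}-y)\partial_y$ vanishes at $0$ and $1$. So $L_j-L_0$ preserves $\Xi$ for $j\ge1$. Hence, if a homogeneous vector is orthogonal to $\Xi$, so are its descendants. By $(*)$, $\Xi\perp J_n$. But $J_n$ is by definition the annihilator of a finite-dimensional subspace of $\cF(X)$. So $\Xi$ lies in that subspace, which proves \eqref{inF}.

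By Section 2.2, $\mathcal Y$ therefore defines a $\cV\otimes\cV$-module map $E_1\otimes E_2\to\cF(X)$.

\smallskip\noindent\textit{Conclusion.} Take $E_1=M(Y)$ and $E_2=M(Z)$. The map lifts to the semisimple module \eqref{ss}. By Schur's lemma $\mathcal Y=\mathcal Y_\alpha$ for some $\alpha$. This proves (b).

Now let $E$ be any module with weights in one coset. Since $\cV$ is self-contragredient, the action on $E$ gives an intertwining operator of type $\binom{\cV}{E'\,E}$ \cite{FHL}. Each $e'\in E'$ then gives a $\cV$-module map from $E$ to $\cF(1)$, which is a direct sum of copies of the $M(Z)$. These maps separate the points of $E$. Each $\Hom_\cV(E,M(Z))$ is finite-dimensional, because a nonzero map is onto the lowest weight space of $M(Z)$. So $E$ embeds in a finite sum of the $M(Z)$.

An arbitrary module is the direct sum of its parts in the various cosets, and we have just seen that only finitely many cosets can occur. This proves (a). Lemma \ref{voa} supplies the rest.\qed

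\subsection{Orbifolds and categorical symmetries}

\begin{corollary}\label{orb}
Let $G$ be a finite group, and $\bD$ a faithful braided $G$-crossed fusion category whose equivariantization $\bD^G$ is unitary. Then $G$ acts faithfully on a simple self-contragredient VOA $\cV$ of CFT-type, with
$$\Mod\cV\cong\bD_e,\qquad\mathbf{TwMod}_G\,\cV\cong\bD,\qquad\Mod\cV^G\cong\bD^G.$$
This applies to every braided $G$-crossed extension of a pointed MTC.
\end{corollary}

\begin{proof}
Realize $\bD^G$ as $\Mod\mathcal W$ by Theorem \ref{main}. The algebra $B_G$ of functions on $G$ lies in $\mathbf{Rep}\,G\subset\bD^G$. It is connected, simple and commutative, with trivial twist. Such algebras are simple VOA extensions, and their local modules are the modules of the extension \cite{HKL,CKM}. Let $\cV$ be this extension, so that $\cV^G=\mathcal W$. The nonvacuum simple $\mathcal W$-modules have weights $\ge h_0$. So $\cV$ is of CFT-type with $\cV_1=0$, and hence is self-contragredient.

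When $\cV$ lies in a vertex tensor category of $\cV^G$-modules, the $B_G$-modules in that category are exactly the sums of twisted $\cV$-modules in it, and they form a braided $G$-crossed category \cite{McR}. Here the category is all of $\Mod\cV^G$, so we get all ordinary twisted modules. The category of $B_G$-modules in $\bD^G$ is $\bD$ \cite{DGNO}.

If $\bD_e$ is pointed, then $\bD^G$ is weakly group-theoretical. Such categories are unitary \cite{GHR}, and every braiding on a unitary fusion category is unitary \cite{Gal}.
\end{proof}

So for a pointed MTC, and any homomorphism from $G$ to its orthogonal group, the two cohomological obstructions of \cite{ENO} are the only obstructions to a realization by VOAs of this kind.

\begin{corollary}\label{fus}
For every unitary fusion category $\mathbf F$ there is a conformal inclusion $\mathcal W\subseteq\cV$ of simple VOAs of CFT-type, with $\Mod\cV\cong\mathbf{Vec}$ and $\Mod\mathcal W\cong\mathcal Z(\mathbf F)$, such that the modules of the algebra $\cV$ in $\Mod\mathcal W$ form $\mathbf F$.
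\end{corollary}

\begin{proof}
The centre $\mathcal Z(\mathbf F)$ is a unitary MTC. It contains a connected \'etale algebra whose modules form $\mathbf F$ and whose local modules form $\mathbf{Vec}$ \cite{DMNO}. Argue as before.
\end{proof}

\appendix
\section{Positivity}

\subsection{Criteria for nefness}

For a real function $m$ on the cuts of $T$, put $[m]=\sum m(\{i\})\psi_i-\sum m(S)\Delta_S$. A \textit{vertex} is a partition of $T$ into at least four \textit{parts}. On the corresponding factor of a boundary stratum, $[m]$ restricts to the class of the induced function on unions of parts. Every curve meets the interior of some closed stratum containing it. So $[m]$ is nef if, at each vertex, it is a nonnegative combination of cotangent classes and boundary divisors.

We use two standard relations. The class $\psi_P+\psi_Q$ is the sum of the divisors separating $P$ from $Q$. The class $\psi_P$ is the sum of the divisors separating $P$ from two other given parts. By the first relation, it suffices to find at each vertex a weighted graph on the parts, in which each $P$ has degree $\le m(P)$ and each boundary cut $S$ is crossed by weight $\ge m(S)$.

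In the complete graph on $n$ parts with all degrees $1$, a cut with $j$ parts on one side has weight $j(n-j)/(n-1)\ge4/3$. Hence
\begin{equation}\label{bdd}[m]\text{ is nef if }m>0\text{ and }\max m\le\tfrac43\min m.\end{equation}

Pulling back from $\Mbar_{0,U}$, $U\subseteq T$, replaces $m(S)$ by $m(S\cap U)$, taken to be $0$ if $S$ does not split $U$. Let $\kappa_U$ be the pullback of $\kappa=[1]$. For $U'\subseteq U$, the difference $\kappa_U-\kappa_{U'}$ is a sum of pullbacks of cotangent classes. So it is nef.

\subsection{Two families of nef classes}

Let the points of a finite set $U$ have distinct real \textit{masses}. The mass of a subset is that of its heaviest point. Let $\cH\subset\mathbb R$. For each index $\tau$, let $A_\tau,B_\tau,C_\tau$ be disjoint subsets whose union is not $U$, with $A_\tau\cup B_\tau$ disjoint from the sets of all other indices. Assume:
\begin{itemize}
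\item the masses in $C_\tau$ lie in $\cH$;
\item the masses in $A_\tau\cup B_\tau$ exceed those in $C_\tau$, and lie in an interval disjoint from $\cH$;
\item if the heaviest point of $U$ lies in $A_\tau\cup B_\tau$, then $A_\tau$ and $B_\tau$ are both nonempty.
\end{itemize}
A subset of $A_\tau\cup B_\tau\cup C_\tau$ is \textit{$\tau$-pure}. It is \textit{mixed} if it also meets two of the three sets.

\begin{lemma}\label{cyc}
Let $m=2$ on the cuts which have a mixed side, or whose lighter side has mass in $\cH$. Let $m=1$ on the other cuts. Then $[m]$ is nef.
\end{lemma}

\begin{proof}
Fix a vertex, with parts $P_1,P_2,\ldots$ in order of decreasing mass. Call a part \textit{double} if $m=2$ on it. Call a side of a boundary cut \textit{deep} if it is mixed, or is the lighter side and has mass in $\cH$. We arrange the parts around a circle, with each double part occurring twice, so that every deep side occupies at least two arcs. Joining neighbours by edges of weight $1/2$ then gives the required graph.

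Divide the circle into two halves. Put each double part in both. For each $\tau$, put the other parts contained in $A_\tau$ in one half, and those contained in $B_\tau$ in the opposite half. Then every deep side meets both halves. Indeed, if it is the lighter side with mass in $\cH$, its heaviest part is double. If it is mixed, it contains a mixed part, or a part inside $C_\tau$, or parts inside both $A_\tau$ and $B_\tau$. Parts of the first two sorts are double.

It remains to order the halves so that every deep side is interrupted at both junctions. Call a part \textit{free} if it lies in no deep side. If there are two occurrences of free parts, put them at the junctions. Assume there are not.

We first find a $\tau$-pure part $Q$, meeting $A_\tau\cup B_\tau$, such that every deep side containing $Q$ is $\tau$-pure. If $P_1$ is not free, it lies in a mixed side, and we take $Q=P_1$. In this case every deep side meeting $A_\tau\cup B_\tau$ is $\tau$-pure, by the interval hypothesis. If $P_1$ is free, it is not double, so the mass of $P_2$ is not in $\cH$. Since $P_2$ is not free, we can take $Q=P_2$.

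The parts which are not $\tau$-pure have at least two occurrences. For there is at least one such part, and if there is only one, its complement is mixed, so it is double.

Suppose there is a free part $P$. It is not double, so some other part $Q'$ is not $\tau$-pure. Put $P$ at one junction. Put $Q$ and $Q'$ on opposite sides of the other, exchanging the halves assigned to $A_\tau$ and $B_\tau$ if necessary. Every deep side omits $P$, and omits $Q$ or $Q'$.

Suppose there is no free part, so that $Q=P_1$. The parts meeting $A_\tau\cup B_\tau$ are then $\tau$-pure. By the third hypothesis they have occurrences $Q_1,Q_2$ in opposite halves. The parts which are not $\tau$-pure can also be given occurrences $Q_1',Q_2'$ in opposite halves. (If they all lie in a single $A_{\tau'}$, then no part lies in $B_{\tau'}$, and the constraint for $\tau'$ is unnecessary. The same holds with $A$ and $B$ exchanged.) Use the cyclic order $Q_1'\cdots Q_1\,Q_2'\cdots Q_2$. Every deep side omits both $Q_i$ or both $Q_i'$.
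\end{proof}

\begin{lemma}\label{star}
Let $i\in T$, and let $G_1,\ldots,G_4$ be disjoint subsets of $T\setminus\{i\}$. Suppose they are all nonempty, or else do not cover $T\setminus\{i\}$. Let $m=1$ on the cuts $\{i\}\cup G'$ with $\emptyset\ne G'\subseteq G_j$ for some $j$. Let $m(\{i\})=2$, and $m=0$ otherwise. Then $[m]$ is nef. If only one $G_j$ is nonempty, $m(\{i\})=1$ suffices.
\end{lemma}

\begin{proof}
With one group $G$, the class with $m(\{i\})=1$ is $\kappa_{T\setminus G}-\kappa_{T\setminus(G\cup\{i\})}$. In general fix a vertex, and let $P$ be the part containing $i$. If $P\ne\{i\}$, at most one group matters, and we are reduced to the first case. So let $P=\{i\}$.

Suppose some other part $Q$ lies in no group. If all remaining parts lie in one group, we are again in the first case. Otherwise choose two of them, $Q'$ and $Q''$, not lying in a common group. Every boundary side $S\ni i$ with $m(S)=1$ omits both $Q,Q'$ or both $Q,Q''$. Apply the relation for $\psi_P$ to these two pairs. If instead every other part lies in a group, choose one part in each of the four groups and divide them into two pairs.
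\end{proof}

\subsection{Proof of Proposition \ref{nef}}

Below, $O(1)$ is bounded by an absolute constant, independent of $h_0$. We will find a function $m'$ with $[m']$ nef, such that $m=h_0+m'+O(1)$ on boundary cuts and $h_i\ge h_0+m'(\{i\})-O(1)$. Then $\mathcal L(m)-2\kappa$ is the sum of $[m']$, nonnegative multiples of the $\psi_i$, and a class $[h_0+O(1)]$. The last is nef by \eqref{bdd} once $h_0$ is large. This fixes $h_0$.

Let $m^0$ be defined like $m$, but using the depth $h_0+K+\beta(|S|_\tau)$ on all small mixed clusters, including stars and pairs.

\smallskip\noindent\textit{The function $m^0$.} For a cut $S|S'$, write $\mu_0=\mu(\min(\lambda(S),\lambda(S')))$. If $S$ is small and mixed, then $\lambda(S')>\Lambda/2$ by (R1), so $\mu_0\ge h_0+K$. Therefore
\begin{equation}\label{m0}
m^0=\mu_0+\max\Big(\beta(|S|_\tau)-(\mu_0-h_0-K)_+\Big)_+ ,
\end{equation}
where the maximum is over both sides and all $\tau$ for which that side is mixed. A side can be small and mixed for only one $\tau$.

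Choose independent random variables $\vartheta_i\ge1$ with $\Pr(\vartheta_i>t)=1/t$. Give the point $i$ the mass $\lambda_i\vartheta_i$ and the random size $|i|_\tau\vartheta_i$. Extend both to sets by taking maxima. For positive numbers $x_i$ with sum $x$,
$$\Pr(\max x_i\vartheta_i>tx)\le1/t,\qquad\Pr(\max x_i\vartheta_i<x/t)\le e^{-t}.$$
So the logarithm of $\max x_i\vartheta_i/x$ has expected absolute value $O(1)$.

Call $\tau$ \textit{active} if $T$ has random size $\ge t_K$ and, in case $\lambda(T)>\lambda^+$, has mass $\ge t_K\lambda/\epsilon$. If the $a$'s or $b$'s of $\tau$ occur in $T$, this fails with probability at most $2e^{-K}$.

Let $\widehat m$ be given by \eqref{m0}, using masses for lengths, random sizes for sizes, and only active $\tau$. Both $\mu$ and $\beta$ change by at most $1$ when their argument doubles, and $\beta\le K$. Hence $m^0=\mathbb E\,\widehat m+O(1)$. We show that $[\widehat m-h_0]$ is almost surely nef.

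Write $\mu-h_0$ as the sum of the indicator functions of the maximal intervals on which $\mu\ge h_0+j$, for $j\ge1$. The unbounded intervals are the $[t_r,\infty)$. For each batch and each $r\le K$, \textit{attach} to $r$ the bounded interval with $j=2K+1-r$ which contains the plateau. Let $\cH_r$ be the union of the intervals attached to $r$. It contains the plateau of every batch with $K\ge r$, and meets no valley.

Let $U_t$ be the set of points of mass $\ge t$. An unattached interval $[t,t')$ contributes the nef class $\kappa_{U_t}-\kappa_{U_{t'}}$.

For each $r$, apply Lemma \ref{cyc} to $U_{t_r}$ and $\cH_r$. The indices are the active $\tau$ with $K\ge r$. The sets $A_\tau,B_\tau,C_\tau$ consist of the points of kinds $a,b,\chi$ with random size $<t_r$. Their masses lie in the valley or on the plateau, which gives the first two hypotheses. Suppose the heaviest point lies in $A_\tau\cup B_\tau$. Then $\lambda(T)\le\lambda^+$ by activity, and all $a$'s and $b$'s of $\tau$ lie in $A_\tau\cup B_\tau$. So (R2) gives the third hypothesis.

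These classes add up to $[\widehat m-h_0]$. This is clear on a cut where no $\beta$ is positive. On any other cut, let the lighter side have height $h_0+K+E$. Its mass lies between $t_K$ and the end of the valley. So it lies in $\cH_r$ for the largest $\min(E,K)$ of the indices $r\le K$. A side is mixed, in the sense of Lemma \ref{cyc}, for the largest $\beta$ of those indices. The extra contribution is thus $(\beta-E)_+$, as in \eqref{m0}.

\smallskip\noindent\textit{The function $m-m^0$.} This is supported on cuts with a side which is a star. Let $i$ be a possible centre. Its possible leaves form one group if $i$ has kind $a$ or $b$, and at most four groups if it has kind $\chi$. Keep each possible leaf in its group independently, with probability $1-1/\eta$. Take $\eta$ times the expectation of the function in Lemma \ref{star}, using $0$ when its hypothesis fails.

If the hypothesis fails, all other points of $T$ are leaves which were kept, and fewer than four groups occur. By (R1) and (R2) there are then at least $1/\epsilon\ge\eta^2$ such points. So failure has probability $\le1/\eta$. We obtain a nef class whose value on a star with centre $i$ and $n$ leaves is $\eta(1-1/\eta)^n+O(1)$.

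Its value at $\{i\}$ is at most $\eta$ for kinds $a,b$, and at most $2\eta$ for kind $\chi$. These amounts are available. Indeed, when stars occur, regularity gives $m(\{i\})=h_0+K$ and $h_0+2K$ respectively.

If a small star is not a pair, regularity shows that $\mu_0=h_0+K$ on its cut, and that the other side has no commutator rule. So $m-m^0$ is the last term of \eqref{depth}, which we have matched. The same holds for a pair, up to $O(1)$ and counting both centres, provided its complement contains an $a$ or $b$ of the same commutator.

For any remaining pair, its two points are centres of no other stars. If its rule determines $m$ on the cut, then $0\le m-m^0\le2\eta+3$, and we scale its two contributions by a suitable factor in $[0,1]$. Otherwise we omit them. If both sides of a cut are pairs, we use just one of greatest depth.

Each cut receives contributions from boundedly many centres. Adding all these functions to $\mathbb E\,\widehat m-h_0$ gives the required $m'$.\qed

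\end{document}
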